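\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,hmargin=2.8cm,vmargin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\jv}{\langle v\rangle}

\title[Relaxation without a priori bounds]{Relaxation to equilibrium without
a priori bounds for the Boltzmann equation with hard potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

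\begin{document}

\begin{abstract}
We study the large-time behaviour of the Boltzmann equation on the
three-dimensional torus, for hard potentials with or without angular cutoff. For
arbitrary data with finite mass, energy and entropy, and for kernels that include
hard spheres and all hard inverse power laws, we prove that renormalized solutions
approach the set of global Maxwellians at a quantitative rate. No regularity, lower
bound or control of the hydrodynamic quantities is assumed. In time average, the
rate is algebraic in a truncated Hellinger distance and logarithmic in $L^1$. The
underlying inequality also gives the almost exponential convergence of Desvillettes
and Villani under integral bounds alone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $H$-theorem leads one to expect that a dilute gas in a periodic box relaxes to
a global Maxwellian. For large data, the quantitative form of this statement is
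conditional. Desvillettes and Villani \cite{DV} obtained a rate for solutions that
stay uniformly smooth and uniformly positive. Without angular cutoff, the theory of
Imbert and Silvestre \cite{IS} reduces these hypotheses to pointwise bounds on the
densities of mass, energy and entropy. Li, Li and Xu \cite{LLX} recently
constructed, for all hard potentials, solutions that obey such bounds for a short
time. Whether the bounds persist is unknown in the physical range, and for very
hard potentials singularities do form \cite{BCG,JSW}. The solutions that exist
globally for arbitrary data are the renormalized ones \cite{DL1,AV}, and as far as
we know no rate of relaxation has been proved for them. In this paper we prove a
rate that requires only finite mass, energy and entropy of the initial datum.

The equation is
\begin{equation}\label{eq:B}
\partial_tf+v\cdot\partial_xf=Q(f,f),\qquad f|_{t=0}=f_{in},
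\end{equation}
where $f(t,x,v)\ge0$, $x\in\T^3=\R^3/\mathbb Z^3$, $v\in\R^3$, and
\[
Q(f,f)=\int_{\R^3\times\mathbb S^2}B\,(f'f'_*-ff_*)\,d\sigma\,dv_* .
\]
Here $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|z|}2\sigma,\qquad
v'_*=\frac{v+v_*}2-\frac{|z|}2\sigma,\qquad z=v-v_* .
\]
Let $\theta$ be the angle between $z$ and $\sigma$. The kernel is symmetrized so
that it vanishes for $\theta>\pi/2$, and we assume
\begin{equation}\label{kern}
B=|z|^\gamma b(\cos\theta),\qquad
b_0\le b(\cos\theta)\le b_1\theta^{-2-2s}\quad(0<\theta\le\pi/2),
\end{equation}
with $\gamma\ge0$, $0<s<1$ and $b_0,b_1>0$. This covers all the non-cutoff kernels
of \cite{LLX}, and also cutoff kernels such as that of hard spheres. Hard spheres,
Maxwellian molecules and the hard inverse power laws all satisfy \eqref{kern} with
$\gamma+2s<2$.

\subsection{Notations and Main Results}

We write $\cT=\partial_t+v\cdot\partial_x$ and $\jv=(1+|v|^2)^{1/2}$, and $B_R$ is
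the ball of radius $R$ in $\R^3$ centred at the origin. Let $\cI$ be the span of
$1,v_1,v_2,v_3,|v|^2$. A \emph{Maxwellian} is an integrable function $e^{p(v)}$
with $p\in\cI$; it does not depend on $(t,x)$ unless we say so. Topological
properties and convexity of sets of Maxwellians refer to $p$. Put
\[
\ell=\max\{2,\gamma+2s\}
\]
and, for $G=G(v)\ge0$,
\[
m(G)=\int_{\R^3}G\jv^\ell dv,\qquad
D(G)=\int_{\R^6\times\mathbb S^2}B\big(\sqrt{G'G'_*}-\sqrt{GG_*}\big)^2
d\sigma\,dv_*\,dv .
\]
Since $4(\sqrt a-\sqrt b)^2\le(a-b)\log(a/b)$, the functional $D$ is bounded by
Boltzmann's entropy dissipation. For $f=f(x,v)$ we set $\rho=\int f\,dv$, and we
measure the distance to a Maxwellian $M$ by
\[
\cE(f,M)=\int_{\T^3}\min\Big\{1,\ \int_{\R^3}\big(\sqrt f-\sqrt M\big)^2dv\Big\}dx .
\]

\begin{definition}\label{def}
Fix $\gamma,s,b_0,b_1$ and $E\ge1$. For a time interval $I$, let $\cS_E(I)$ be the
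set of non-negative $f\in C(I;L^1_{x,v})$ such that, for some $b$ satisfying
\eqref{kern}, the following hold.
\begin{enumerate}
\item[(a)] Either $b$ is integrable on $\mathbb S^2$ and $f$ is a renormalized
solution of $\cT f=Q(f,f)$ in the sense of DiPerna and Lions \cite{DL1}, or $f$ is
a classical solution. The latter means that $f$ is $C^1$ in $(t,x)$, $C^2$ in $v$,
and decays rapidly in $v$ together with these derivatives, locally uniformly in $t$.
\item[(b)] For all $t\in I$,
\begin{equation}\label{bounds}
\iint f\,dxdv=1,\qquad \iint f\big(\jv^\ell+|\log f|\big)dxdv\le E,\qquad
\int_I\int_{\T^3}D(f)\,dxdt\le E .
\end{equation}
\end{enumerate}
Let $\overline\cS_E$ be the set of limits, in $L^1([0,T]\times\T^3\times\R^3)$ for
every $T$, of sequences in $\cS_E([0,\infty))$.
\end{definition}

If $\gamma+2s\le2$, then $\ell=2$ and \emph{\eqref{bounds} is no restriction}. It
follows from the conservation of mass and the energy and entropy inequalities, with
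$E$ depending only on $\iint f_{in}(|v|^2+|\log f_{in}|)$. (The mass is normalized
by multiplying $b$ by a constant.) Thus $\overline\cS_E$ contains every global
classical solution and, in the cutoff case, every DiPerna--Lions solution
satisfying these inequalities. Such solutions exist for all data
\cite{DL1,DL2}. If $b$ is not integrable and $\gamma+2s<2$, the stability theorem
of Alexandre and Villani \cite{AV}, applied to the kernels $\min\{b,n\}$, gives for
every datum a renormalized solution with defect measure that lies in
$\overline\cS_E$.

\begin{theorem}\label{main}
There exist a compact set $\cK$ of Maxwellians and a constant $C$, depending only
on $E,\gamma,s,b_0,b_1$, with the following property. For every
$f\in\overline\cS_E$ there are $M_0,M_1,\ldots\in\cK$ such that, with
$M_t=M_{\lfloor t\rfloor}$:
\begin{enumerate}
\item[(i)] $\displaystyle\int_0^\infty\cE\big(f(t),M_t\big)^2dt\le C$.
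\item[(ii)] For $0<\eps\le1$, the set of times at which
$\|f(t)-M_t\|_{L^1_{x,v}}>\eps$ has measure at most $e^{C/\eps}$. Moreover,
\[
\frac1T\int_0^T\|f(t)-M_t\|_{L^1_{x,v}}dt\le\frac C{\log T}\qquad(T\ge2).
\]
\item[(iii)] $\displaystyle\int_0^\infty
\big|\{x\in\T^3:\ \rho(t,x)\notin[\tfrac12,2]\}\big|^2dt\le C$.
\end{enumerate}
\end{theorem}

The second result concerns the relative entropy
$\cH(f|M)=\iint(f\log\frac fM-f+M)\,dxdv$.

\begin{theorem}\label{cond}
Let $\gamma\ge0$ and $0<s<1$ be arbitrary. Let $f\in\cS_E([0,\infty))$ conserve
total momentum and energy, and let $M_\infty$ be the Maxwellian with the same mass,
momentum and energy. Assume that, as for classical solutions,
\begin{equation}\label{Hthm}
\cH(f(t_2)|M_\infty)+\int_{t_1}^{t_2}\!\!\int_{\T^3}D(f)\,dxdt\le
\cH(f(t_1)|M_\infty)\qquad(0\le t_1\le t_2).
\end{equation}
If, for some $q>\ell/2$,
\begin{equation}\label{Lq}
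\sup_{t\ge0}\Big(\int_{\T^3}\rho^q\,dx+\iint f\big(\jv^2+\log_+f\big)^qdxdv\Big)
<\infty,
\end{equation}
then
\[
\cH(f(t)|M_\infty)\le C(1+t)^{-\alpha},\qquad
\frac1\alpha=\frac{2q^2}{(q-1)^2}-2+\frac\ell{2q}.
\]
In particular, $\cH(f(t)|M_\infty)=O(t^{-\infty})$ if \eqref{Lq} holds for all $q$.
\end{theorem}

\begin{remark}
Theorem \ref{cond} reaches the conclusion of \cite{DV} with no bound on
derivatives, no lower bound and no bound that is pointwise in $x$. It includes the
range $\gamma+2s>2$, which is treated locally in time in \cite{LLX} and lies
outside the scope of \cite{IS}.
\end{remark}

\begin{remark}\label{rem:limit}
We do not prove that $M_t$ converges. When $\|f(t)-M_t\|_{L^1}$ is small, the mass
and momentum of $M_t$ are close to those of $f(t)$. Its temperature is not
identified, because we cannot exclude the escape of energy to large velocities. If
$f$ conserves momentum and energy and $\sup_t\iint f|v|^k<\infty$ for some $k>2$,
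interpolation gives $\|M_t-M_\infty\|_{L^1}\le C\|f(t)-M_t\|_{L^1}^{1-2/k}$. In that
case (ii) holds for $M_\infty$, with the rate $(\log T)^{-(1-2/k)}$.
\end{remark}

\begin{remark}
The constants come from compactness arguments and are not explicit. We do not know
whether the logarithm in (ii) is optimal, but there is a heuristic reason for it.
Bounded entropy allows a mass $\eps$ to sit in a cold droplet of diameter
$e^{-c/\eps}$, whose interior is shielded from the rest of the gas.
\end{remark}

\subsection{Related works}

For renormalized solutions with cutoff, convergence to Maxwellians along
subsequences of times is classical; see Desvillettes \cite{Des} and Lions
\cite{Lio}, who proved strong convergence. These arguments show that a solution
with vanishing dissipation is a Maxwellian. They do not estimate the distance in
terms of the dissipation, and they leave open the question in Remark
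\ref{rem:limit}. We refer to \cite{Vil} for a survey.

The quantitative theory for large data starts with \cite{DV}. For hard spheres,
Gualdani, Mischler and Mouhot \cite{GMM} improved the rate to an exponential one
under hypotheses of the same nature. Recently Lee \cite{Lee} developed an entropy
method that avoids Sobolev regularity, and He, Jiang, Kim, Lee and Park \cite{HJK}
studied large solutions under a criterion of kinetic concentration. To our
knowledge, all previous rates for large data in three dimensions rest on bounds
that are not known to follow from the initial datum. Unconditional pointwise bounds
have just been obtained for hard spheres in one space dimension \cite{Zhu}. In
three dimensions, the preprint \cite{OAI} claims that entropy solutions are not
unique. Theorem \ref{main} applies to all of them.

Several of our tools come from earlier work. Bounding a renormalized collision term
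by the square root of the dissipation is a standard step in hydrodynamic limits
\cite{BGL,GSR}. Identity \eqref{AVid} below is that of Alexandre and Villani
\cite{AV}. Lemma \ref{lem:stab} follows the stability argument of Bianchi and
Egnell \cite{BE}, and Lemma \ref{lem:comp} is due to Lions \cite{Lio}. Proposition
\ref{prop:av} is a variant of the averaging lemmas of \cite{GLPS,DLM}. Proving a
time-integrated coercivity estimate by contradiction goes back to Guo \cite{Guo},
in the perturbative setting.

\subsection{Difficulty and methodology}

The dissipation vanishes on all local Maxwellians, so the transport operator must
be used to compare different points $x$. In \cite{DV} this is done by
differentiating macroscopic quantities in time, which requires smoothness. For a
renormalized solution we do not even have the local conservation laws of momentum
and energy. We also have to allow small sets on which the gas is arbitrarily dense,
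hot or rarefied.

We therefore work only with bounded functions of $f$. Let $\delta^2$ be the
dissipation over a unit time interval. Our main estimate, Theorem \ref{thm:key},
provides a Maxwellian $M$ such that
\begin{equation}\label{keyintro}
\int_0^1\cE(f,M)\,dt\le C_\Lambda\big(\delta^2+\delta\,\omega_\Lambda\big),\qquad
\omega_\Lambda^2=\int_0^1\!\!\int_{\T^3}m(f)\one_{\{m(f)>\Lambda\}}\,dxdt .
\end{equation}
If there is no concentration, then $\omega_\Lambda=0$ and \eqref{keyintro} is as
strong as linear hypocoercivity. In general $\omega_\Lambda^2\le E$, and we obtain
an unconditional bound of order $\delta$.

\subsection{Proof scheme for Theorem \ref{main}}

Let $\phi$ be a truncation of $\log(f/M)$.
\begin{enumerate}
\item We bound $\cT\phi$ by $D+\sqrt{Dm}$ in the dual of $C^1_v$, pointwise in
$(t,x)$ and uniformly in the angular cutoff.
\item At a point $(t,x)$ where $\phi$ is small in measure on a fixed ball of
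velocities, the dissipation controls the distance from $\phi$ to $\cI$. No bound on
the local mass or energy is needed.
\item The remaining points may carry fluctuations of order one. An averaging lemma
with a source in $L^2+L^1$, applied to $\phi^2$, shows that their measure is
negligible compared with $\|\phi\|_{L^2}^2$.
\item If \eqref{keyintro} failed, the normalized fluctuations would converge
strongly to a solution of the free transport equation with values in $\cI$. Such a
solution does not depend on $(t,x)$, and the choice of $M$ forces it to vanish.
\end{enumerate}

\subsection{Choice of parameters}\label{sub:par}

The Maxwellians of unit mass with $\int M(\jv^2+|\log M|)dv\le E$ lie in a nonempty
compact set $\cK_0$. We fix a compact convex neighbourhood $\cK$ of $\cK_0$ and a
compact convex neighbourhood $\cK'$ of $\cK$, both made of Maxwellians. We also fix
a smooth, odd, nondecreasing function $\zeta$ such that $\zeta(u)=u$ for $|u|\le1$
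and $\zeta$ is constant for $u\ge2$. It is extended to $\pm\infty$ by continuity.
Finally,
\[
\chi_R(v)=(1-|v|^2/R^2)_+^2 .
\]

\subsection{Organization of the paper and conventions for constants}

Section \ref{s:pre} contains the estimates in the velocity variable, and Section
\ref{s:hypo} those involving transport. Inequality \eqref{keyintro} is proved in
Section \ref{s:apriori}, and the two theorems in Section \ref{s:main}. The appendix
records the changes of variables that we use. Positive constants $c,C$ may change
from line to line. They depend on $E,\gamma,s,b_0,b_1$ and on the parameters fixed
in each statement, but never on $\int b\,d\sigma$.

\section{Preliminary Estimates}\label{s:pre}

In this section $G=G(v)\ge0$ satisfies $m(G)<\infty$. An integral written without a
measure is taken over all of $(v,v_*,\sigma)$. We often use the pre-postcollisional
change of variables $(v,v_*,\sigma)\mapsto(v',v'_*,z/|z|)$, which preserves
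$B\,d\sigma\,dv_*\,dv$.

\subsection{Upper bound for the renormalized collision operator}

\begin{proposition}\label{prop:up}
Let $K,R\ge1$, and let $\Psi\in C^1([0,\infty)\times\R^3)$ be supported in
$[0,K]\times\overline B_R$. Suppose that $b$ is integrable, or that $G\in C^2$
decays rapidly together with its derivatives. Then
\[
\Big|\int_{\R^3}Q(G,G)\,\Psi(G(v),v)\,dv\Big|\le
C\|\Psi\|_{C^1}\Big(D(G)+\sqrt{D(G)m(G)}\Big).
\]
\end{proposition}

\begin{proof}
The second case follows from the first, applied to $\min\{b,n\}$ with $n\to\infty$.
So let $b$ be integrable, and write $D=D(G)$, $m=m(G)$. Choose
$\eta\in C_c^\infty(B_{R+1})$ with $0\le\eta\le1$ and $\eta=1$ on $B_R$, and put
\[
\varpi(v,v')=\min\{1,|v'-v|\}\big(\one_{B_{R+1}}(v)+\one_{B_{R+1}}(v')\big).
\]

\emph{Step 1 (Kernel bounds).} We claim that, for every $v_*$,
\begin{equation}\label{kb}
\iint B\varpi^2\,d\sigma\,dv+\int\Big|\int B\big(\eta(v')^2-\eta(v)^2\big)d\sigma
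\Big|dv\le C\langle v_*\rangle^{\gamma+2s}.
\end{equation}
Both integrands vanish unless $v$ or $v'$ lies in $B_{R+1}$. Since
$|v'-v_*|=|z|\cos\frac\theta2$, this forces $|z|\le L:=2(|v_*|+R+1)$.

On $\{\theta\ge1/L\}$ the integral of $b$ is at most $CL^{2s}$. We estimate the
terms containing $v$ and $v'$ separately, using \eqref{A1} for the latter, and get
$CL^{\gamma+2s}$.

On $\{\theta\le1/L\}$ we have $|v'-v|\le L\theta/2\le1$, so $v\in B_{R+2}$. The mean
of $v'-v$ over the azimuthal angle is $-z\sin^2\frac\theta2$. By Taylor's formula,
$\varpi^2$ and the azimuthal mean of $\eta(v')^2-\eta(v)^2$ are both
$O(L^2\theta^2)$. Since $\int_{\theta\le1/L}L^2\theta^2b\,d\sigma\le CL^{2s}$, we
obtain \eqref{kb}.

\emph{Step 2 (Reduction to a quadratic form).} Let $w=1/(1+G)$ and
\[
Y=\int B\,G'_*\,\eta(v)^2\,\frac{(w'-w)^2}{w'} .
\]
This is finite, because $(w'-w)^2/w'\le1+G'$. Consider any function $\Psi(y,v)$
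such that, for some $A>0$,
\begin{equation}\label{adm}
|\Psi|\le A,\qquad|\partial_y\Psi|\le\frac{A\,\eta(v)}{(1+y)^2},\qquad
\sqrt y\,|\Psi(y,v')-\Psi(y,v)|\le A\,\varpi(v,v').
\end{equation}
Put $\Phi(v)=\Psi(G(v),v)$. The pre-postcollisional change of variables gives
\[
\int_{\R^3}Q(G,G)\Phi\,dv=\frac12\int B\,(G'G'_*-GG_*)(\Phi-\Phi').
\]
We use $|a-b|\le(\sqrt a-\sqrt b)^2+2|\sqrt a-\sqrt b|\sqrt a$ with $a=G'G'_*$ and
$b=GG_*$. By the Cauchy--Schwarz inequality,
\[
\Big|\int_{\R^3}Q(G,G)\Phi\,dv\Big|\le AD+\sqrt D\,
\Big(\int B\,G'G'_*|\Phi'-\Phi|^2\Big)^{1/2}.
\]
By \eqref{adm},
\[
\sqrt{G'}\,|\Phi'-\Phi|\le A\,\eta(v)\sqrt{G'}\,|w'-w|+A\,\varpi(v,v').
\]
Now $G'\le1/w'$, and $\int BG'_*\varpi^2=\int BG_*\varpi^2\le Cm$ by \eqref{kb}.
Hence
\begin{equation}\label{st2}
\Big|\int_{\R^3}Q(G,G)\Phi\,dv\Big|\le CA\Big(D+\sqrt{D(Y+m)}\Big).
\end{equation}

\emph{Step 3 (Estimate on $Y$).} A direct computation gives
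\begin{equation}\label{AVid}
w^2(G'G'_*-GG_*)=G'_*\frac{(w'-w)^2}{w'}-(G'_*w'-G_*w)+(w+w^2G)(G'_*-G_*).
\end{equation}
Multiply by $B\eta(v)^2$ and integrate. The last term has a non-negative integral,
since $\iint B(G'_*-G_*)\,d\sigma\,dv_*\ge0$ by \eqref{A1}. By \eqref{kb},
\[
\int B\,\eta(v)^2(G'_*w'-G_*w)=\int B\,G_*w\big(\eta(v')^2-\eta(v)^2\big)\le Cm .
\]
Thus $Y\le\int Q(G,G)w^2\eta^2dv+Cm$. The function $\eta(v)^2(1+y)^{-2}$ satisfies
\eqref{adm} with $A=C$, so \eqref{st2} gives $Y\le C(D+\sqrt{D(Y+m)}+m)$. Therefore
$Y\le C(D+m)$.

The function $\Psi$ of the statement satisfies \eqref{adm} with
$A=C\|\Psi\|_{C^1}$. Inserting the bound for $Y$ in \eqref{st2} completes the
proof.
\end{proof}

\subsection{Coercivity of the entropy dissipation}

Let $D_0$ be defined as $D$, but with the kernel $B_0=\min\{1,|z|^\gamma\}$ on the
whole sphere. The symmetry $\sigma\mapsto-\sigma$ shows that $D_0\le2D/b_0$.

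\begin{proposition}\label{prop:coer}
There exist $R\ge1$, $c_0>0$ and $C$ with the following property. For $M\in\cK$ and
$G\ge0$, set
\[
\phi=\zeta\big(\log(G/M)\big),\qquad a=\int_{\R^3}\phi^2\chi_R\,dv,
\]
and let $\Pi$ be the orthogonal projection of $L^2(\chi_R\,dv)$ onto $\cI$. Then
\begin{align}
\min\big\{1,\|\sqrt G-\sqrt M\|_{L^2_v}^2\big\}&\le C\big(a+D(G)\big),\label{S1}\\
\int_{\R^3}(\phi-\Pi\phi)^2\chi_R\,dv&\le C\big(D(G)+\one_{\{a>c_0\}}\big).\label{S2}
\end{align}
\end{proposition}

The first lemma shows that a Maxwellian bulk with small dissipation leaves no room
for additional mass, either in spikes or at large velocities.

\begin{lemma}\label{lem:meas}
Let $M$ be a Maxwellian. If $G_n\to M$ locally in measure and $D_0(G_n)\to0$, then
$G_n\to M$ in $L^1(\R^3)$.
\end{lemma}

\begin{proof}
We drop the index $n$ from $G_n$. Let
\[
J=\big(\sqrt{G'G'_*}-\sqrt{GG_*}\big)^2,\qquad d(v)=\iint B_0J\,d\sigma\,dv_*,
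\]
so that $\int d\,dv=D_0(G)$. We use only angles $\theta\in[\pi/3,\pi/2]$, and the
inequality
\begin{equation}\label{GG}
GG_*\le2G'G'_*+2J .
\end{equation}

\emph{Step 1 (Bounded velocities).} Fix $r\ge1$. The set
$Z=\{u\in B_{r+2}:|G(u)/M(u)-1|>1/2\}$ has measure tending to zero. For $v\in B_r$,
consider the pairs $(v_*,\sigma)$ with $1\le|z|\le2$ and
$\theta\in[\pi/3,\pi/2]$. They form a set of fixed measure, on which
$v_*,v',v'_*\in B_{r+2}$. By \eqref{A1} and \eqref{A2}, the subset on which one of
these three velocities lies in $Z$ has measure at most $C|Z|$.

Off this subset, \eqref{GG} and $M'M'_*=MM_*$ give $G(v)\le9M(v)+C_rJ$. Averaging,
we get $G\le9M+C_rd$ on $B_r$ for large $n$. So the sequence is uniformly
integrable on $B_r$, and it converges to $M$ in $L^1(B_r)$.

\emph{Step 2 (Large velocities).} For large $n$, we have $G\ge M/2$ on a subset $S$
of $B_1$ of measure at least $|B_1|/2$. Let $r\ge50$, $r\le|v|\le1.1r$, $v_*\in S$
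and $\theta\in[\pi/3,\pi/2]$. Then $|v'-v_*|$ and $|v'_*-v_*|$ lie between $|z|/2$
and $\sqrt3|z|/2$. Consequently $|v'|,|v'_*|\in[r/3,r]$. Integrating \eqref{GG} and
using the pre-postcollisional change of variables, we obtain
\begin{equation}\label{shell}
\int_{r\le|v|\le1.1r}G\le C\int_{r\le|v|\le1.1r}d
+C\Big(\int_{r/3\le|v|\le r}G\Big)^2,
\end{equation}
with $C$ independent of $r$ and $n$.

Fix $r_0\ge50$, and put $r_j=1.1^jr_0$ and $\mu_j=\int_{r_0/3\le|v|\le r_j}G$. Each
$v$ lies in at most $13$ of the annuli $\{r_j/3\le|v|\le r_j\}$. Summing
\eqref{shell} therefore gives
\[
\mu_{j+1}\le\mu_0+C_1D_0(G)+C_1\mu_j^2,
\]
with $C_1$ independent of $j,r_0,n$. By Step 1, $\mu_0$ tends to
$\int_{r_0/3\le|v|\le r_0}M$. So, if we first take $r_0$ large and then $n$ large,
$\mu_0+C_1D_0(G)$ is as small as we wish. Once it is below $1/(4C_1)$, induction
gives $\mu_j\le2(\mu_0+C_1D_0(G))$ for all $j$. The tails are thus uniformly small,
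and the lemma follows from Step 1.
\end{proof}

\begin{lemma}\label{lem:stab}
There exist $\eps_0>0$ and $C$ such that, if $M\in\cK$ and
$\|\sqrt G-\sqrt M\|_{L^2}\le\eps_0$, then
$\|\sqrt G-\sqrt N\|_{L^2}^2\le CD_0(G)$ for some $N\in\cK'$.
\end{lemma}

\begin{proof}
We use the spectral gap of the linearized operator (see
\cite[Theorem 1.1]{BM}): if $N$ is a Maxwellian and $\varphi\in L^2(N\,dv)$ is
orthogonal to $\cI$, then
\begin{equation}\label{gap}
\int B_0NN_*(\varphi'+\varphi'_*-\varphi-\varphi_*)^2\ge
\lambda\int_{\R^3}N\varphi^2dv,\qquad\lambda>0 .
\end{equation}
By translation and dilation of $v$, the constant $\lambda$ is uniform for
$N\in\cK'$.

Choose $N\in\cK'$ minimizing the $L^2$ norm of $h=\sqrt G-\sqrt N$. Then
$\|h\|_{L^2}\le\eps_0$ and $\|\sqrt N-\sqrt M\|_{L^2}\le2\eps_0$. For small
$\eps_0$, this makes $N$ an interior point of $\cK'$. The first-order condition
says that $\varphi=h/\sqrt N$ is orthogonal to $\cI$ in $L^2(N\,dv)$. We have
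\[
\sqrt{G'G'_*}-\sqrt{GG_*}=\sqrt{NN_*}\,(\varphi'+\varphi'_*-\varphi-\varphi_*)
+h'h'_*-hh_* .
\]
Since $B_0\le1$, \eqref{gap} gives
$\sqrt{D_0(G)}\ge\sqrt\lambda\,\|h\|_{L^2}-C\|h\|_{L^2}^2$. The last term is
absorbed when $\eps_0$ is small.
\end{proof}

\begin{proof}[Completing the proof of Proposition \ref{prop:coer}]
There exist $R$ and $c_0$ such that $a\le c_0$ and $D(G)\le c_0$ imply
$\|G-M\|_{L^1}\le\eps_0^2$. Otherwise, taking $R=n$, $c_0=1/n$ and a convergent
subsequence of the corresponding Maxwellians, we would contradict Lemma
\ref{lem:meas}. Fix this $R$.

If $a>c_0$ or $D(G)>c_0$, both estimates are trivial because $\phi$ is bounded. In
the remaining case $\|\sqrt G-\sqrt M\|_{L^2}\le\eps_0$. Lemma \ref{lem:stab} gives
$N=Me^P\in\cK'$, with $P\in\cI$, such that $\|\sqrt G-\sqrt N\|^2_{L^2}\le CD(G)$.
The map $y\mapsto\zeta(\log(y^2/M(v)))$ is Lipschitz on $[0,\infty)$, uniformly for
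$v\in B_R$ and $M\in\cK$. Hence
\begin{equation}\label{zP}
\int(\phi-\zeta(P))^2\chi_R\,dv\le CD(G),\qquad
\int\zeta(P)^2\chi_R\,dv\le C\big(a+D(G)\big)\le Cc_0 .
\end{equation}
The polynomial $P$ stays in a compact subset of $\cI$, and the last integral
vanishes only at $P=0$. After decreasing $c_0$, we thus have $|P|\le1$ on $B_R$, so
that $\zeta(P)=P$ there. The first inequality in \eqref{zP} now gives \eqref{S2}.
The second gives $\|\sqrt N-\sqrt M\|_{L^2}^2\le C(a+D(G))$, and \eqref{S1} follows.
\end{proof}

We shall also need the following compactness property. We include its short proof.

\begin{lemma}\label{lem:comp}
Suppose that $\int G_n(\jv^2+|\log G_n|)dv$ is bounded, $G_n\rightharpoonup G$ in
$L^1$, and $D_0(G_n)\to0$. Then $G_n\to G$ strongly in $L^1$, and $G$ is a
Maxwellian or zero.
\end{lemma}

\begin{proof}
If $G=0$ the convergence is strong, since $G_n\ge0$. Let $G\ne0$. Write the
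collision operator with kernel $B_0$ as $Q_0^+(G,G)-G\,\nu(G)$, where
$\nu(G)=\iint B_0G_*\,d\sigma\,dv_*$. By the Cauchy--Schwarz inequality,
\[
\|Q_0^+(G_n,G_n)-G_n\nu(G_n)\|_{L^1}\le C\|G_n\|_{L^1}\sqrt{D_0(G_n)}\to0 .
\]
The operator $Q_0^+$ is bilinear and bounded on $L^1$. By \cite[Theorem 2.1]{BD},
it also satisfies $\|Q_0^+(g,g)\|_{\dot H^1}\le C\|\jv g\|_{L^2}^2$. The truncations
$\min\{G_n,K\}\one_{B_K}$ approximate $G_n$ in $L^1$ uniformly in $n$, so
$Q_0^+(G_n,G_n)$ is relatively compact in $L^1$.

Moreover $\nu(G_n)\to\nu(G)>0$ locally uniformly. Hence $G_n\to G$ in $L^1_{loc}$,
and then in $L^1$ by the energy bound. Fatou's lemma gives $GG_*=G'G'_*$ almost
everywhere. It is classical that a nonzero solution of this equation with finite
mass and energy is a Maxwellian; see \cite{Lio,Vil}.
\end{proof}

\section{Hypoelliptic estimates}\label{s:hypo}

We write $U=[0,1]\times\T^3$. We consider bounded functions $g$ on $U\times\R^3$,
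supported in $\{|v|\le R\}$, such that $\cT g\in L^1$ and, for almost every $(t,x)$,
\begin{equation}\label{src}
\Big|\int_{\R^3}(\cT g)\,\psi\,dv\Big|\le\big(S+\tilde S\big)(t,x)\,
\|\psi\|_{C^1(\overline B_R)}\qquad\text{for all }\psi\in C^1(\R^3).
\end{equation}
Here $S$ and $\tilde S$ are non-negative functions on $U$.

\subsection{Compactness of velocity averages}

In the next statement the $L^1$ part of the source is measured on the quadratic
scale. This is what allows for fluctuations of order one on small sets.

\begin{proposition}\label{prop:av}
Let $(\eps_n)$ be a bounded sequence of positive numbers. Let $g_n$ be uniformly
bounded and satisfy \eqref{src} with a fixed $R$, and suppose that
\[
\|g_n\|_{L^2}\le C\eps_n,\qquad
\|S_n\|_{L^2(U)}^2+\|\tilde S_n\|_{L^1(U)}=o(\eps_n^2).
\]
Then $\eps_n^{-1}\int g_n\,dv$ is relatively compact in $L^2(U)$. Every weak limit
$g$ of $g_n/\eps_n$ satisfies $\cT g=0$.
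\end{proposition}

\begin{proof}
We have $\|S_n+\tilde S_n\|_{L^1}=o(\eps_n)$, which gives the last assertion. Put
$A_n=\int g_n\,dv$. Taking $\psi=1$ in \eqref{src}, we see that each Fourier
coefficient in $x$ of $A_n/\eps_n$ is bounded in $W^{1,1}(0,1)$. It is therefore
relatively compact in $L^2(0,1)$. It remains to prove that
\begin{equation}\label{LP}
\|\Delta_jA_n\|_{L^2(U)}\le C2^{-j/16}\eps_n\qquad(j\ge1),
\end{equation}
where $\Delta_j$ is the Littlewood--Paley projection in $x$ on frequencies
$|k|\approx2^j$. Its kernel satisfies
$|K_j|+2^{-j}|\nabla K_j|\le C2^{3j}(1+2^j|x|)^{-4}$ on $\T^3$.

We drop the index $n$, and extend $g,S,\tilde S$ by zero for $t\notin[0,1]$. We
treat $t\in[1/2,1]$; the other half of the interval is handled by reversing time.
Let $\tau_j=2^{-1-7j/8}$ and write $\Delta_jA=X_j+Z_j$, where
\[
X_j(t,x)=\frac1{\tau_j}\int_0^{\tau_j}\!\!\int_{\R^3}
\Delta_jg(t-\tau,x-\tau v,v)\,dv\,d\tau .
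\]

\emph{Step 1 (Estimate on $X_j$).} In the Fourier variables $(\xi,k)$ dual to
$(t,x)$, the average over $\tau$ is a multiplier. Its modulus is at most
$\min\{1,2/(\tau_j|\xi+k\cdot v|)\}$, and the square of this function has integral
at most $C/(\tau_j|k|)$ over $v\in B_R$. The Cauchy--Schwarz inequality in $v$ and
Plancherel's theorem give
\[
\|X_j\|_{L^2}^2\le C(2^j\tau_j)^{-1}\|g\|_{L^2}^2\le C2^{-j/8}\eps^2 .
\]

\emph{Step 2 (Estimate on $Z_j$).} Integration along characteristics gives
\[
Z_j(t,x)=\frac1{\tau_j}\int_0^{\tau_j}\!\!\int_0^\tau\!\!\iint
K_j(x-y-rv)\,(\cT g)(t-r,y,v)\,dv\,dy\,dr\,d\tau .
\]
By \eqref{src}, $|Z_j|\le W_j*(S+\tilde S)$, where the convolution is in $(t,x)$ and
\[
W_j(r,y)=\one_{[0,\tau_j]}(r)\sup_{|u|\le R\tau_j}
\big(|K_j|+\tau_j|\nabla K_j|\big)(y-u).
\]
We have $\|W_j\|_{L^1}\le C\tau_j(1+2^j\tau_j)^4\le C2^{-3j/8}$. Also $|Z_j|\le C$,
because $g$ is bounded. These two bounds on $Z_j$ imply
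\[
|Z_j|^2\le2(W_j*S)^2+C\,W_j*\tilde S .
\]
By Young's inequality, $\|Z_j\|_{L^2}^2\le C2^{-3j/8}\eps^2$. This proves
\eqref{LP}.
\end{proof}

\subsection{Rigidity of the free transport}

\begin{lemma}\label{lem:rig}
Let $F\in L^1_{loc}(U\times\R^3)$ satisfy $\cT F=0$. Suppose either that
$F(t,x,\cdot)\in\cI$ for almost every $(t,x)$, or that $F(t,x,\cdot)$ is a
Maxwellian or zero for almost every $(t,x)$. Then $F$ does not depend on $(t,x)$.
\end{lemma}

\begin{proof}
We have $F(t,x,v)=F(t',x+(t'-t)v,v)$ for almost all $(t,t',x,v)$. Hence, for almost
every pair of points $(t,x)$ and $(t',x')$, the functions $F(t,x,\cdot)$ and
$F(t',x',\cdot)$ agree on the whole lattice $(x'-x+\mathbb Z^3)/(t'-t)$. A
polynomial that vanishes on this lattice is zero, which settles the first case. In
the second case, either both functions are zero, or both are positive and we apply
the same argument to their logarithms.
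\end{proof}

\section{\emph{A priori} estimates}\label{s:apriori}

For $f\in\cS_E([0,1])$ and $\Lambda\ge1$, we write $D=D(f(t,x,\cdot))$ and
$m=m(f(t,x,\cdot))$, and we set
\[
\delta^2=\int_UD,\qquad\omega_\Lambda^2=\int_Um\,\one_{\{m>\Lambda\}},\qquad
\kappa=\delta^2+\delta\,\omega_\Lambda .
\]
By \eqref{bounds}, $\kappa\le C\delta$.

\begin{theorem}\label{thm:key}
For every $\Lambda\ge1$ there is $C_\Lambda$ such that, for each
$f\in\cS_E([0,1])$, some $M\in\cK$ satisfies
\begin{equation}\label{key1}
\int_0^1\cE(f(t),M)\,dt\le C_\Lambda\,\kappa
\end{equation}
and, for almost every $t\in[0,1]$,
\begin{equation}\label{key2}
\cE(f(t),M)\le C_\Lambda\Big(\delta+\int_{\T^3}D(t,x)\,dx\Big).
\end{equation}
\end{theorem}

We first explain how Proposition \ref{prop:av} applies to solutions. Let
$\beta(y,v)$ be bounded and supported in $\{|v|\le R\}$, with $\partial_y\beta$ of
class $C^1$ and compactly supported in $[0,\infty)\times\R^3$. Then
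$g=\beta(f,v)$ satisfies
\[
\cT g=\partial_y\beta(f,v)\,Q(f,f)\in L^1 .
\]
This is clear for classical solutions. For renormalized solutions it follows from
their absolute continuity along almost every characteristic \cite{DL1}. Apply
Proposition \ref{prop:up} to $\Psi=\psi\,\partial_y\beta$. It shows that
\eqref{src} holds with
\[
S=C\sqrt{\Lambda D},\qquad\tilde S=C\big(D+\sqrt{Dm}\,\one_{\{m>\Lambda\}}\big).
\]
In particular,
\begin{equation}\label{srcb}
\|S\|_{L^2}^2+\|\tilde S\|_{L^1}\le C_\Lambda\kappa,\qquad
\|S+\tilde S\|_{L^1}\le C_\Lambda\delta .
\end{equation}
The constants depend on $\beta$ only through the support and the $C^1$ norm of
$\partial_y\beta$.

\begin{proposition}\label{prop:qual}
If $f_n\in\cS_E([0,1])$ and $\delta_n\to0$, then a subsequence converges locally in
measure on $U\times\R^3$ to a Maxwellian in $\cK_0$.
\end{proposition}

\begin{proof}
By \eqref{bounds} and the Dunford--Pettis theorem, we may assume that
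$f_n\rightharpoonup f$ in $L^1(U\times\R^3)$, with $\|f\|_{L^1}=1$. Let $\beta_K$ be
smooth, with $0\le\beta_K(y)\le y$, $\beta_K(y)=y$ for $y\le K$, and $\beta_K$
constant for $y\ge2K$. Then $\|f_n-\beta_K(f_n)\|_{L^1}\le E/\log K$.

For $\psi\in C_c^\infty(\R^3)$, apply Proposition \ref{prop:av} with $\eps_n=1$ to
$\beta_K(f_n)\psi$, and let $K\to\infty$. We find that $\cT f=0$ and that
$\int f_n\psi\,dv\to\int f\psi\,dv$ in $L^1(U)$. After a further extraction, the
following holds at almost every $(t,x)$: this convergence takes place for a
countable dense family of $\psi$, and $D(f_n(t,x,\cdot))\to0$.

Let $w_n=\int f_n(\jv^2+|\log f_n|)dv$. At such a point, Lemma \ref{lem:comp}
applies to every subsequence along which $w_n(t,x)$ is bounded. By Fatou's lemma,
$\liminf w_n<\infty$ almost everywhere. So $f(t,x,\cdot)$ is a Maxwellian or zero
for almost every $(t,x)$. Moreover, for each $L$,
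\[
\one_{\{w_n\le L\}}\|f_n-f\|_{L^1_v}\to0\qquad\text{almost everywhere in }U .
\]
Since $|\{w_n>L\}|\le E/L$, it follows that $\|f_n-f\|_{L^1_v}\to0$ in measure on
$U$. By Lemma \ref{lem:rig}, $f$ is a single Maxwellian. It has unit mass, and it
belongs to $\cK_0$ by Fatou's lemma.
\end{proof}

\begin{proof}[Completing the proof of Theorem \ref{thm:key}]
Let $R,c_0,\Pi$ be given by Proposition \ref{prop:coer}, and write $\chi=\chi_R$.
For $M\in\cK$ put
\[
\phi=\zeta\big(\log(f/M)\big),\qquad a(t,x)=\int_{\R^3}\phi^2\chi\,dv .
\]
Choose $M\in\cK$ to minimize $\eps^2=\int_Ua$. The main point is that
\begin{equation}\label{claim}
\eps^2\le C_\Lambda\kappa .
\end{equation}
Suppose that this fails. Then there are $f_n\in\cS_E([0,1])$, with corresponding
$M_n,\phi_n,a_n,\eps_n,\kappa_n$, such that $\eps_n>0$ and
$\kappa_n/\eps_n^2\to0$. We pass to subsequences without further mention.

\emph{Step 1 (Orthogonality).} The $\eps_n$ are bounded, so $\delta_n\to0$. By
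Proposition \ref{prop:qual}, $f_n$ converges locally in measure to some
$\overline M\in\cK_0$. Using $\overline M$ as a competitor, we get $\eps_n\to0$.
Any limit point $N$ of $(M_n)$ then satisfies
$\int\zeta(\log(\overline M/N))^2\chi\,dv=0$, so $M_n\to\overline M$.

Thus $M_n$ is interior to $\cK$ for large $n$, and the first-order condition reads
\[
\int_{U\times\R^3}(\zeta\zeta')\big(\log(f_n/M_n)\big)\,p\,\chi=0\qquad(p\in\cI).
\]
Since $|\zeta\zeta'-\zeta|\le C\zeta^2$, we deduce that
\begin{equation}\label{orth}
\int_{U\times\R^3}\phi_n\,p\,\chi=O(\eps_n^2)\qquad(p\in\cI).
\end{equation}

\emph{Step 2 (The set of large fluctuations).} The functions $\phi_n^2\chi$ and
$\phi_n\,p\,\chi$, for $p\in\cI$, have the form $\beta_n(f_n,v)$ considered above.
The bounds on $\partial_y\beta_n$ are uniform because $M_n\in\cK$. The $L^2$ norms
of these functions are $O(\eps_n)$. By \eqref{srcb}, Proposition \ref{prop:av}
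applies to all of them.

For $\phi_n^2\chi$, it shows that $a_n/\eps_n$ is relatively compact in $L^2(U)$.
But $\|a_n/\eps_n\|_{L^1}=\eps_n\to0$, so $a_n/\eps_n\to0$ in $L^2(U)$. By
Chebyshev's inequality,
\[
|\{a_n>c_0\}|=o(\eps_n^2).
\]
Integrating \eqref{S2} over $U$ now gives
\begin{equation}\label{micro}
\int_{U\times\R^3}(\phi_n-\Pi\phi_n)^2\chi\le C\delta_n^2+o(\eps_n^2)=o(\eps_n^2).
\end{equation}

\emph{Step 3 (Passage to the limit).} Proposition \ref{prop:av}, applied to
$\phi_n\,p\,\chi$ with $p$ in a basis of $\cI$, shows that $\Pi\phi_n/\eps_n$
converges strongly to some $P\in L^2(U;\cI)$. By \eqref{micro},
$\phi_n/\eps_n\to P$ in $L^2(\chi\,dtdxdv)$. Hence
\[
\int_{U\times\R^3}P^2\chi=1 .
\]
The same proposition gives $\cT P=0$ for $|v|<R$. As $P$ is a polynomial in $v$,
this equation holds for all $v$. By Lemma \ref{lem:rig}, $P$ is a fixed element of
$\cI$. Taking $p=P$ in \eqref{orth} and dividing by $\eps_n$, we get
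$\int P^2\chi=0$. This contradiction proves \eqref{claim}.

\emph{Step 4 (Conclusion).} By \eqref{S1}, for almost every $t$,
\begin{equation}\label{Ea}
\cE(f(t),M)\le C\int_{\T^3}(a+D)\,dx .
\end{equation}
Together with \eqref{claim}, this gives \eqref{key1}. Next, apply \eqref{src} to
$\phi^2\chi$ with $\psi=1$. By \eqref{srcb}, the total variation of
$t\mapsto\int a\,dx$ on $[0,1]$ is at most $C_\Lambda\delta$. The mean of this
function is $\eps^2\le C_\Lambda\delta$. So $\int a\,dx\le C_\Lambda\delta$ for all
$t$, and \eqref{key2} follows from \eqref{Ea}.
\end{proof}

\section{Proof of the main results}\label{s:main}

For $f\in\cS_E([0,\infty))$ we apply Theorem \ref{thm:key} on each interval
$[k,k+1]$, and we denote the corresponding objects by $M_k$, $\delta_k$ and
$\omega_{\Lambda,k}$. For a Maxwellian $M$ and a fixed time, we use the set
\[
\Omega=\big\{x:\ \|\sqrt f-\sqrt M\|_{L^2_v}>1\big\},\qquad
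\text{which satisfies }|\Omega|\le\cE(f,M).
\]

\subsection{Proof of Theorem \ref{main}}

\emph{Step 1 (Proof of \textup{(i)}).} First let $f\in\cS_E([0,\infty))$, and take
$\Lambda=1$. Since $\cE\le1$, \eqref{key2} gives, for almost every $t\in[k,k+1]$,
\[
\cE(f(t),M_k)^2\le C\Big(\delta_k^2+\int_{\T^3}D(t,x)\,dx\Big).
\]
Integrating in $t$, summing over $k$ and using \eqref{bounds}, we obtain (i).

Now let $f$ be the limit of a sequence $f_n\in\cS_E([0,\infty))$, with Maxwellians
$M^n_k$. By a diagonal extraction, $M_k^n\to M_k\in\cK$ for every $k$, and
$f_n(t)\to f(t)$ in $L^1$ for almost every $t$. The functional $\cE$ is continuous
for the $L^1$ topology, so (i) follows from Fatou's lemma. The first two relations
in \eqref{bounds} also pass to the limit, for almost every $t$.

\emph{Step 2 (Proof of \textup{(ii)}).} Fix such a time, and write
$\cE=\cE(f(t),M_t)$. Off $\Omega$ we have
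$\|f-M_t\|_{L^1_v}\le C\|\sqrt f-\sqrt{M_t}\|_{L^2_v}$. Hence
\[
\|f-M_t\|_{L^1_{x,v}}\le C\sqrt\cE+\int_\Omega\rho\,dx .
\]
Let $K>1$. At points where $f>Ke^{-|v|}$, we have $\log K\le\log f+|v|$. Therefore
\[
\int_\Omega\rho\,dx\le CK\cE+\frac E{\log K}.
\]
The choice $K=(2/\cE)^{1/2}$ gives
\begin{equation}\label{log}
\|f(t)-M_t\|_{L^1_{x,v}}\le\frac C{\log(2/\cE)} .
\end{equation}
If the left-hand side exceeds $\eps$, then $\cE\ge e^{-C/\eps}$. By (i), the set of
such times has measure at most $Ce^{2C/\eps}$, which is the first assertion after
enlarging $C$. For the second, take $\eps=2C/\log T$ with $T$ large. The
exceptional set then has measure at most $\sqrt T$, and $\|f(t)-M_t\|_{L^1}$ is
always bounded by a constant.

\emph{Step 3 (Proof of \textup{(iii)}).} By \eqref{log}, there is $c>0$ such that
the mass $\bar\rho$ of $M_t$ lies in $[3/4,5/4]$ whenever $\cE\le c$. Since
$|\sqrt\rho-\sqrt{\bar\rho}|\le\|\sqrt f-\sqrt{M_t}\|_{L^2_v}$, the set
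$\{\rho\notin[1/2,2]\}$ then has measure at most $C\cE$. This bound is trivial when
$\cE>c$, so (iii) follows from (i). \qed

\subsection{Proof of Theorem \ref{cond}}

Constants may now depend on $q$, $M_\infty$ and the bound \eqref{Lq}. Put
\[
\cH_k=\cH(f(k)|M_\infty),\qquad\vartheta=\Big(1-\frac1q\Big)^2,\qquad
\vartheta'=1-\frac\ell{2q}.
\]
We use the elementary inequalities
\begin{equation}\label{elem}
(\sqrt a-\sqrt b)^2\le a\log\frac ab-a+b\le
C(\sqrt a-\sqrt b)^2\Big(1+\log_+\frac ab\Big).
\end{equation}

\emph{Step 1 (Entropy in terms of $\cE$).} Let $M\in\cK$. By H\"older's inequality
on $\Omega$ and \eqref{Lq},
\[
\iint(\sqrt f-\sqrt M)^2dxdv\le\cE(f,M)+\int_\Omega(\rho+C)\,dx\le
C\,\cE(f,M)^{1-1/q}.
\]
With $W=\jv^2+\log_+f$, we have $1+\log_+(f/M)\le CW$ and $\iint(f+M)W^q\le C$. So
\eqref{elem} and H\"older's inequality give $\cH(f|M)\le C\cE(f,M)^\vartheta$.

The conservation laws imply that
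$\cH(f|M)=\cH(f|M_\infty)+\cH(M_\infty|M)\ge\cH(f|M_\infty)$. Using the
monotonicity in \eqref{Hthm}, Jensen's inequality and \eqref{key1}, we obtain
\begin{equation}\label{rec}
\cH_{k+1}\le C\Big(\int_k^{k+1}\cE(f,M_k)\,dt\Big)^\vartheta\le
C_\Lambda\big(\delta_k^2+\delta_k\,\omega_{\Lambda,k}\big)^\vartheta .
\end{equation}

\emph{Step 2 (The concentration term).} Choose $\Lambda=4m(M_\infty)$, and let
$h=\sqrt f-\sqrt{M_\infty}$. From $f\le2h^2+2M_\infty$ we get
\[
m(f)\one_{\{m(f)>\Lambda\}}\le4\int_{\R^3}h^2\jv^\ell dv .
\]
By H\"older's inequality, \eqref{Lq}, \eqref{elem} and \eqref{Hthm}, it follows that
$\omega_{\Lambda,k}^2\le C\cH_k^{\vartheta'}$.

\emph{Step 3 (Iteration).} By \eqref{Hthm},
$\delta_k^2\le\cH_k-\cH_{k+1}\le C\cH_k^{\vartheta'}$. So \eqref{rec} yields
\[
\cH_{k+1}^{2/\vartheta}\le C\,(\cH_k-\cH_{k+1})\,\cH_k^{\vartheta'} .
\]
Note that $2/\vartheta-\vartheta'=1+1/\alpha$. If $\cH_{k+1}\ge\cH_k/2$, we deduce
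that
\[
\cH_k-\cH_{k+1}\ge c\,\cH_k^{1+1/\alpha}.
\]
The same inequality holds if $\cH_{k+1}<\cH_k/2$, because $\cH_k\le\cH_0$. As long
as $\cH_{k+1}>0$, convexity then gives
$\cH_{k+1}^{-1/\alpha}-\cH_k^{-1/\alpha}\ge c/\alpha$. Hence
$\cH_k\le C(1+k)^{-\alpha}$, and monotonicity extends this bound to all times. \qed

\appendix
\section{Change of variables}

The following formulas are standard; see \cite[Lemma 1]{ADVW} and the appendix of
\cite{LLX}. Fix $v$. Let $\psi\ge0$, and let $\beta(\theta)\ge0$ be supported in
$[0,\pi/2]$. For every $\gamma\ge0$,
\begin{align}
\iint|z|^\gamma\beta(\theta)\psi(v'_*)\,d\sigma\,dv_*&=
\iint\frac{|z|^\gamma\beta(\theta)}{\cos^{3+\gamma}\frac\theta2}\,\psi(v_*)\,
d\sigma\,dv_*,\label{A1}\\
\iint|z|^\gamma\beta(\theta)\psi(v')\,d\sigma\,dv_*&=
\iint\frac{|z|^\gamma\beta(\theta)}{\sin^{3+\gamma}\frac\theta2}\,\psi(v_*)\,
d\sigma\,dv_* .\label{A2}
\end{align}
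Indeed, both sides are unchanged when $\psi$ is rotated about $v$, so it suffices to
take $\psi$ radial about $v$. The formulas then follow by a dilation of $z$, since
$|v'_*-v|=|z|\cos\frac\theta2$ and $|v'-v|=|z|\sin\frac\theta2$. Exchanging the two
particles shows that \eqref{A1} also holds for fixed $v_*$, with $\psi(v')$,
$\psi(v)$ and $dv$ in place of $\psi(v'_*)$, $\psi(v_*)$ and $dv_*$.

\end{document}
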